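\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=25mm, right=25mm, bottom=30mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\newcommand{\N}{\mathbb N}
\newcommand{\bN}{\beta\mathbb N}
\newcommand{\go}{\mathsf{go}}
\newcommand{\halt}{\mathsf{stop}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}
\title{\Large\textbf{FINITE SEMIGROUPS IN $\bN$ AND STAR-FREE LANGUAGES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hindman's theorem follows from the existence of a one-element subsemigroup of $\bN$, and every other finite subsemigroup yields a Ramsey theorem of its own. Zelenyuk proved that $\bN$ contains no non-trivial finite group. We show that, up to homomorphic images, this is the only restriction: a finite semigroup is an image of a finite subsemigroup of $\bN$ if and only if all of its subgroups are trivial. Equivalently, the finite subsemigroups of $\bN$ recognise precisely the star-free languages. This gives an extension of Hindman's theorem for every star-free language.\par
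The proof rests on the construction of `independent' families of ultrafilters. These also show that every finite automaton, with no restriction on groups, can be realised by addition in $\bN$.
\end{abstract}

\section{Introduction}
Let $A$ be a finite alphabet. We write $A^*$ for the set of finite words on $A$ and $A^+$ for the set of non-empty ones. A \textit{language} is a subset of $A^+$. Suppose that for each letter $a\in A$ we have a sequence $x^a_1<x^a_2<\cdots$ in $\N=\{1,2,\ldots\}$. We say that a sum
$$x^{a_1}_{n_1}+x^{a_2}_{n_2}+\cdots+x^{a_k}_{n_k},\qquad\text{where } n_1<n_2<\cdots<n_k,$$
has \textit{pattern} $a_1a_2\cdots a_k$. Given a finite colouring of $\N$, how much control can we have over the way in which the colour of a sum depends on its pattern?

By Hindman's theorem \cite{H}, we can choose the sequences so that the colour does not depend on the pattern at all. It is harder to keep some information about the pattern while hiding the rest. For example, we might want the sums with pattern $abab\cdots ab$ to lie in a fixed set $E$ and all other sums to lie outside it, with a bound on the number of colours used that is independent of the colouring. The obvious approach is to record the letters in the binary digits of the terms. But then a colouring can count the changes from $a$ to $b$ modulo a large number, and so no such bound exists. Counting arguments of this kind are very powerful. In their Ramsey characterisation of eventually periodic words, Ivan, Leader and Zamboni \cite{ILZ} used them to rule out a Ramsey theorem for pairs formed from the alternating sums of a single sequence. They went on to ask about sums whose coefficients follow other prescribed patterns. In this paper each letter has its own sequence, with no linear relation imposed between the sequences, and we ask which languages can be controlled.

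The natural setting is the semigroup $\bN$ of ultrafilters on $\N$, in which $B\in p+q$ if and only if $\{n:B-n\in q\}\in p$. We refer to \cite{HS} for background. The Galvin--Glazer proof derives Hindman's theorem from an idempotent of $\bN$, and the same argument turns any finite subsemigroup of $\bN$ into a Ramsey theorem. Which finite semigroups are available?

This is an old problem. In the negative direction, Zelenyuk \cite{Z1} proved that all finite subgroups of $\bN$ are trivial. Thus every finite subsemigroup of $\bN$ is \textit{aperiodic}, meaning that its subgroups are trivial, or equivalently (in multiplicative notation) that it satisfies $s^n=s^{n+1}$ for some $n$. In the positive direction, the examples known for a long time consisted entirely of idempotents. They include the rectangular bands, and certain chains of these (see Zelenyuk \cite{Z2} and Hindman, Strauss and Zelenyuk \cite{HSZ}). Even the existence of $p$ with $p\neq p+p=p+p+p$, which is tied to a question of van Douwen \cite{vD} on continuous homomorphisms, was open for decades before Zelenyuk \cite{Z3} settled it. He then constructed elements of every finite order \cite{Z4}, and further families have followed, such as the direct products of null semigroups and rectangular bands \cite{ZZ} (see also \cite{Z5}).

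We show that the finite subsemigroups of $\bN$ are as varied as the absence of groups allows. A homomorphism $h$ defined on $A^+$ \textit{recognises} a language $L$ if $h(w)$ determines whether or not $w\in L$. A language is \textit{star-free} if it can be built from finite languages by Boolean operations and concatenation. By a theorem of Sch\"utzenberger \cite{S}, these are exactly the languages recognised by homomorphisms to finite aperiodic semigroups.

\begin{theorem}\label{main}
A finite semigroup is a homomorphic image of a finite subsemigroup of $\bN$ if and only if it is aperiodic. A language $L\subseteq A^+$ is recognised by a homomorphism from $A^+$ to a finite subsemigroup of $\bN$ if and only if it is star-free.
\end{theorem}

(One cannot ask for an isomorphic copy here: as we recall in Section 5, there is an aperiodic semigroup with three elements that does not embed in $\bN$.)

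The Ramsey theorem that results is the following. It applies in particular to the language of the words $abab\cdots ab$, which is star-free.

\begin{theorem}\label{ramsey}
Let $L\subseteq A^+$ be star-free. Then there exist a set $E\subseteq\N$ and a homomorphism $h$ from $A^+$ to a finite semigroup with the following property. For every finite colouring of $\N$ there are sequences $x^a_1<x^a_2<\cdots$, one for each $a\in A$, such that the colour of a sum with pattern $w$ depends only on $h(w)$, and the sum belongs to $E$ if and only if $w\in L$.
\end{theorem}

The proof of Theorem \ref{main} has two parts. The first is an induction on finite semigroups. It reduces the problem to finding ultrafilters $\xi_i$ that are `independent', in the sense that the sums $\alpha+\xi_i$ can be prescribed separately by a single choice of $\alpha$. The second part is the construction of such ultrafilters.

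\begin{theorem}\label{tool}
There exist a subsemigroup $Q$ of $\bN$ and idempotents $q_1,q_2,\ldots\in Q$ with the following properties.
\begin{enumerate}
\item The monoids $Q_j=q_j+Q+q_j$ are infinite, and $Q=Q_1\supseteq Q_2\supseteq\cdots$.
\item For every $j$ and every non-empty finite set $I$ there exist $j'\geq j$ and elements $\xi_i\in q_j+Q+q_{j'}$ $(i\in I)$ such that, for every choice of $y_i\in Q+q_{j'}$ $(i\in I)$, there is $\alpha\in Q$ with
$$\alpha+\xi_i=y_i\quad\text{for all }i\in I.$$
\end{enumerate}
\end{theorem}

The $\xi_i$ must be distinct, because the $y_i$ can be chosen distinct. As the $\xi_i$ are themselves allowed as values of the $y_i$, we obtain at once that every finite automaton can be realised in $\bN$.

\begin{corollary}\label{action}
For every non-empty finite set $I$ there are distinct $\xi_i\in\bN$ $(i\in I)$ such that for every map $g:I\to I$ there is $p\in\bN$ with $p+\xi_i=\xi_{g(i)}$ for all $i$.
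\end{corollary}

For instance, there are $p$ and $\xi$ with $p+p+\xi=\xi\neq p+\xi$, although Zelenyuk's theorem shows that this cannot happen with $\xi=p$.

Let us indicate where the independence comes from. The idempotents of a minimal right ideal $R$ are all left identities for $R$. So if a piece of information is stored in the choice of such an idempotent, then it is erased when we add an element of $R$ on the right. This erasure is exact, and so no colouring can recover the information. On the other hand, the information may survive when we add a different ultrafilter. Limits of left identities are also used in Zelenyuk's constructions \cite{Z3,Z4}. The additional idea here is to let the stored information be a \textit{pointer}, which tells a reader of the binary expansion to skip a long block of digits. This allows the same block to be read in one context and ignored in another.

In Section 2 we deduce Theorems \ref{main} and \ref{ramsey} from Theorem \ref{tool}, and in Section 3 we prove Theorem \ref{tool}. Section 4 contains a short further application of erasure, to a question of Hindman and Strauss \cite{HSp} about the smallest ideal of $\bN$. We finish with some open problems in Section 5.

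\section{From independent ultrafilters to finite semigroups}
Throughout this section $Q$, $q_j$ and $Q_j$ are as in Theorem \ref{tool}. Note that $q_j$ is the identity of $Q_j$, so that $q_j+q_{j'}=q_{j'}+q_j=q_{j'}$ whenever $j\leq j'$.

Our induction follows the `local divisor' proof of Sch\"utzenberger's theorem (see Diekert and Kufleitner \cite{DK}), and we start by recalling the construction on which that proof is based. Let $M$ be a finite aperiodic monoid and let $m\in M$ with $m\neq1$. On the set $M'=mM\cap Mm$ define
$$xm\circ my=xmy.$$
This is well defined, and it makes $M'$ a monoid with identity $m$. The $n^{\text{th}}$ power of $xm$ in $M'$ is $x^nm$, so $M'$ is aperiodic. Moreover $1\notin M'$: if $mx=1$ then for large $n$ we have $m=m^{n+1}x^n=m^nx^n=1$. Hence $|M'|<|M|$.

To make the induction work we prove more than is needed for Theorem \ref{main}. We ask that the value of a word in $M$ can be `read out', and converted into any prescribed element of a later monoid $Q_{j'}$.

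\begin{theorem}\label{readout}
Let $\phi:A^*\to M$ be a monoid homomorphism, where $A$ is finite and $M$ is finite and aperiodic. Let $I$ be a non-empty finite set and let $j\geq1$. Then there exist $j'\geq j$, a monoid homomorphism $h:A^*\to Q_j$ with finite image, and elements $\xi_i\in Q_j$ $(i\in I)$, such that for every map $y:M\times I\to Q_{j'}$ there is $\alpha\in Q_j$ with
$$\alpha+h(w)+\xi_i=y(\phi(w),i)\quad\text{for all }w\in A^*\text{ and }i\in I.$$
\end{theorem}
\begin{proof}
We use induction on $|M|$ and, for fixed $|M|$, on $|A|$, proving the statement for all $I$ and $j$ at once.

Suppose first that $\phi(a)=1$ for all $a\in A$. This covers the cases when $|M|=1$ or $A$ is empty. Let $h(w)=q_j$ for all $w$, and take $j'$ and the $\xi_i$ from Theorem \ref{tool}. Given $y$, there is $\alpha\in Q$ with $\alpha+\xi_i=y(1,i)$ for all $i$. Since $\xi_i$ and $y(1,i)$ belong to $Q_j$, the element $q_j+\alpha+q_j$ of $Q_j$ is as required.

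Now suppose that there is a letter $c$ with $m=\phi(c)\neq1$, and let $B=A\setminus\{c\}$. Let $A'$ be an alphabet with one letter $[t]$ for each $t\in M$, and let $\psi:(A')^*\to M'$ be the monoid homomorphism given by $\psi([t])=mtm$. Every $w\in A^*\setminus B^*$ can be written uniquely as $w=u_0cu_1c\cdots cu_k$, where $k\geq1$ and $u_0,\ldots,u_k\in B^*$. For such a word we put $w'=[\phi(u_1)]\cdots[\phi(u_{k-1})]$, which is empty if $k=1$. By the definition of $\circ$ we have, in $M$,
\begin{equation}\label{split}
\phi(w)=\phi(u_0)\,\psi(w')\,\phi(u_k).
\end{equation}

We apply the induction hypothesis twice. First we apply it to the restriction of $\phi$ to $B^*$, at level $j$, with index set $I\cup\{*\}$, where $*$ is a new symbol. This gives $j_1\geq j$, a homomorphism $h_1:B^*\to Q_j$, and elements $\xi_i$ $(i\in I)$ and $\xi_*$ of $Q_j$. Then we apply it to $\psi$, at level $j_1$, with index set $M\times I$. This gives $j'\geq j_1$, a homomorphism $h_2:(A')^*\to Q_{j_1}$, and elements $\eta_{t,i}\in Q_{j_1}$.

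By the property of $h_1$, there is $\gamma\in Q_j$ such that, for all $u\in B^*$ and $i\in I$,
$$\gamma+h_1(u)+\xi_*=h_2([\phi(u)])\qquad\text{and}\qquad\gamma+h_1(u)+\xi_i=\eta_{\phi(u),i}.$$
Let $h:A^*\to Q_j$ be the homomorphism that agrees with $h_1$ on $B^*$ and has $h(c)=\xi_*+\gamma$. For $w=u_0cu_1\cdots cu_k$ as above, the first of these two equations gives
$$h(w)=h_1(u_0)+\xi_*+h_2(w')+\gamma+h_1(u_k),$$
where the term $h_2(w')$ is omitted if $k=1$. Since $h_1$ and $h_2$ have finite images, so does $h$. The second equation now gives
\begin{equation}\label{state}
h(w)+\xi_i=h_1(u_0)+\xi_*+h_2(w')+\eta_{\phi(u_k),i}.
\end{equation}
This holds as written even when $k=1$, because then $h_2(w')$ is the identity of $Q_{j_1}$.

Finally, let $y:M\times I\to Q_{j'}$ be given. By the property of $h_2$, for each $s\in M$ there is $\alpha_s\in Q_{j_1}$ such that
$$\alpha_s+h_2(v)+\eta_{t,i}=y(s\,\psi(v)\,t,\,i)\quad\text{for all }v\in(A')^*,\ t\in M\text{ and }i\in I.$$
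By the property of $h_1$, and since $Q_{j'}\subseteq Q_{j_1}$, there is $\alpha\in Q_j$ such that, for all $u\in B^*$ and $i\in I$,
$$\alpha+h_1(u)+\xi_*=\alpha_{\phi(u)}\qquad\text{and}\qquad\alpha+h_1(u)+\xi_i=y(\phi(u),i).$$
The second of these is the required equation for words in $B^*$. For any other word $w$, by (\ref{state}) and (\ref{split}),
$$\alpha+h(w)+\xi_i=\alpha_{\phi(u_0)}+h_2(w')+\eta_{\phi(u_k),i}=y(\phi(w),i).$$
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi:A^+\to S$ be a homomorphism to a finite aperiodic semigroup. Adjoin an identity to $S$ to obtain an aperiodic monoid $M$, extend $\phi$ to $A^*$, and apply Theorem \ref{readout} with $|I|=1$ and $j=1$. Since $Q_{j'}$ is infinite, we may choose $y$ to be injective. It follows that $h(u)=h(w)$ implies $\phi(u)=\phi(w)$. So $T=h(A^+)$ is a finite subsemigroup of $\bN$, and $h(w)\mapsto\phi(w)$ is a well-defined homomorphism from $T$ to $S$.

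Taking $\phi$ to be surjective, we see that every finite aperiodic semigroup is an image of a finite subsemigroup of $\bN$. If $L$ is star-free, then by Sch\"utzenberger's theorem we may take $\phi$ to recognise $L$, and then $h$ recognises $L$ too.

Conversely, every finite subsemigroup of $\bN$ is aperiodic, by Zelenyuk's theorem \cite{Z1}. Hence its images are aperiodic, and the languages that it recognises are star-free.
\end{proof}

The passage to Theorem \ref{ramsey} is the usual Galvin--Glazer argument. We say that a property holds for \textit{$p$-most} $n$ if the set of $n$ having that property belongs to $p$.

\begin{proof}[Proof of Theorem \ref{ramsey}]
Let $h:A^+\to\bN$ be a homomorphism that recognises $L$ and has finite image $T$. Choose disjoint sets $E_t\in t$, for $t\in T$, and let $E$ be the union of the $E_t$ with $t\in h(L)$. Given a finite colouring of $\N$, choose for each $t$ a monochromatic set $B_t\subseteq E_t$ with $B_t\in t$. It is enough to find sequences for which every sum with pattern $w$ lies in $B_{h(w)}$.

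Call an integer $m\geq0$ \textit{suitable} for $w\in A^*$ if $B_{h(wu)}-m\in h(u)$ for all $u\in A^+$. Thus $0$ is suitable for the empty word. Suppose that $m$ is suitable for $w$, and let $a\in A$. Then $B_{h(wa)}-m\in h(a)$, and also $B_{h(wa)+t}-m\in h(a)+t$ for each of the finitely many $t\in T$. Therefore, for $h(a)$-most $x$, the number $m+x$ lies in $B_{h(wa)}$ and is suitable for $wa$.

We now choose the terms by induction on $n$. There are only finitely many sums with all indices less than $n$, including the empty sum, and inductively each is suitable for its pattern. So for each $a$ we can choose $x^a_n$ to serve as $x$ for all of them at once. We can also take it larger than all earlier terms, since an element of a finite subsemigroup of $\bN$ is non-principal.
\end{proof}

\section{Constructing the semigroup $Q$}
In this section we prove Theorem \ref{tool}. We use two standard sets of facts, for which see \cite[Chapters 1, 2 and 4]{HS}. First, the maps $p\mapsto p+z$, for $z\in\bN$, and $p\mapsto n+p$, for $n\in\N$, are continuous on $\bN$. Second, in a closed subsemigroup of $\bN$:
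\begin{itemize}
\item every left ideal contains a minimal left ideal, and every right ideal contains a minimal right ideal;
\item every left ideal meets every minimal right ideal in a set that contains an idempotent;
\item every idempotent of a minimal right ideal $R$ is a left identity for $R$.
\end{itemize}
Ideals are always non-empty. We write $\N_0=\N\cup\{0\}$, and for $n\in\N$ we let $v(n)$ be the largest $k$ such that $2^k$ divides $n$. Let $\mathbb H$ be the closed subsemigroup of $\bN$ consisting of those $p$ with $2^k\N\in p$ for all $k$.

The construction has four stages. In Stage 1 we introduce an operation that attaches to the top of a number a record of where the number begins. In Stage 2 we set up two ways of reading a number, in which these records are treated as pointers. Their role is to ensure that the ultrafilters we construct do not all coincide. Stage 3 is the heart of the proof, and produces one independent pair. In Stage 4 we iterate.

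\medskip
\textit{Stage 1.} Given $p\in\bN$ and a sequence $(x_k)_{k\geq0}$ in $\bN$, define
$$p\la x_k\ra_k=\lim_{n\to p}\,(n+x_{v(n)}).$$
The outer subscript names the index of the sequence. If the sequence is constant, with value $x$, then this is just $p+x$. If $p$ and all of the $x_k$ lie in $\mathbb H$, then so does $p\la x_k\ra_k$.

Fix a minimal right ideal $R$ of $\mathbb H$ and an idempotent $e\in R$, and let
$$C=\{p\in\mathbb H:p+e=e\}.$$
This is a closed subsemigroup, and it contains every idempotent of $R$.

\begin{claim}\label{rules}
Let $p\in C$ and let $x_k\in C$ for all $k$.
\begin{enumerate}
\item[(a)] For every $z\in\bN$ we have $p\la x_k\ra_k+z=p\la x_k+z\ra_k$.
\item[(b)] We have $p\la x_k\ra_k\in C$.
\item[(c)] If $x_k\in e+C$ for all $k$, then $p+x_k=x_k$ for all $k$, and $p\la x_k\ra_k=e\la x_k\ra_k$.
\end{enumerate}
\end{claim}
\begin{proof}
Part (a) follows from the continuity of adding $z$ on the right. It gives $p\la x_k\ra_k+e=p\la e\ra_k=p+e=e$, which is (b).

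The first assertion of (c) is immediate from $p+e=e$. In particular, $e+x_k=x_k$. For fixed $n$, we have $v(n+m)=v(n)$ for $e$-most $m$, because $e\in\mathbb H$. Hence
$$e\la x_k\ra_k=(p+e)\la x_k\ra_k=\lim_{n\to p}\lim_{m\to e}\,(n+m+x_{v(n+m)})=\lim_{n\to p}\,(n+e+x_{v(n)})=p\la x_k\ra_k,$$
as required.
\end{proof}

Let $D$ be the set of all ultrafilters $e\la x_k\ra_k$ with $x_k\in e+C$ for all $k$. By (a) and (b), $D$ is a right ideal of $C$.

\medskip
\textit{Stage 2.} Let $\rho:\N_0\to\N_0$. For $n,t\in\N_0$ and $p\in\bN$, we write $\rho(n+p)=t$ to mean that $\rho(n+m)=t$ for $p$-most $m$. Thus $\rho(n+p+p')=t$ if and only if $\rho(n+m+p')=t$ for $p$-most $m$.

We say that $p$ \textit{sets} $\rho$ to $t$ if $\rho(n+p)=t$ for all $n\in\N_0$, and that $p$ \textit{preserves} $\rho$ if $\rho(n+p)=\rho(n)$ for all $n\in\N_0$. If $p$ sets $\rho$ to $t$, then so does $p'+p$ for every $p'$, and so does $p+p'$ for every $p'$ that preserves $\rho$. We call $\rho$ a \textit{register} if for every $t\in\N_0$ some element of $C$ sets $\rho$ to $t$. By adding $e$ on the left, we may then take this element to lie in $e+C$.

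\begin{claim}\label{first}
There exists a register.
\end{claim}
\begin{proof}
Let $\rho(0)=0$, and let $\rho(n)=v(l)$ when $2^{l-1}\leq n<2^l$. Every non-principal ultrafilter that contains $\{2^{l-1}:v(l)=t\}$ lies in $\mathbb H$ and sets $\rho$ to $t$. So the elements of $\mathbb H$ that set $\rho$ to $t$ form a left ideal of $\mathbb H$. This left ideal contains an idempotent of $R$, and hence an element of $C$.
\end{proof}

Now let $\rho$ be any register. We use it to define two functions $\sigma_0,\sigma_1:\N_0\to\N_0$. An \textit{instruction} is a symbol $\halt(t)$, where $t\in\N_0$, or a symbol $\go(k,i)$, where $k\in\N_0$ and $i\in\{0,1\}$. By fixing a bijection, we identify the set $\N_0$ of values of $\rho$ with the set of all ordered pairs $(I_0,I_1)$ of instructions. For each such pair, choose an element $c(I_0,I_1)\in e+C$ that sets $\rho$ to $(I_0,I_1)$.

To \textit{read $n$ in mode $j$}, where $j\in\{0,1\}$, we look up $\rho(n)=(I_0,I_1)$ and obey $I_j$. If $I_j=\halt(t)$ then we stop, with output $t$. If $I_j=\go(k,i)$ then we go on to read $n\bmod 2^k$ in mode $i$, where $n\bmod 2^k$ denotes the least non-negative residue. Let $\sigma_j(n)$ be the output of this process, with $\sigma_j(n)=0$ if it never stops. Whether or not it stops, we have
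\begin{equation}\label{read}
\sigma_j(n)=\begin{cases}t&\text{if }I_j=\halt(t),\\ \sigma_i(n\bmod2^k)&\text{if }I_j=\go(k,i).\end{cases}
\end{equation}
For $i,j\in\{0,1\}$ and $k\in\N_0$, define
\begin{align*}
C_{ij}&=\{p\in C:\sigma_j(n+p)=\sigma_i(n)\text{ for all }n\in\N_0\},\\
P_{ij}(k)&=\{p\in C:\sigma_j(n+p)=\sigma_i(n\bmod2^k)\text{ for all }n\in\N_0\}.
\end{align*}
Informally, a reader who enters an element of $C_{ij}$ from the top in mode $j$ leaves it at the bottom in mode $i$, while an element of $P_{ij}(k)$ is a pointer to position $k$.

\begin{claim}\label{pointers}
The following hold for all $h,i,j\in\{0,1\}$ and all $p\in C$.
\begin{enumerate}
\item[(a)] The set $C_{ij}$ is closed, and $C_{hi}+C_{ij}\subseteq C_{hj}$.
\item[(b)] If $I_j=\go(k,i)$ then $c(I_0,I_1)\in P_{ij}(k)$.
\item[(c)] If $k$ is fixed and $x_l\in P_{ij}(k)$ for all $l$, then $p\la x_l\ra_l\in P_{ij}(k)$. In particular, $C+P_{ij}(k)\subseteq P_{ij}(k)$.
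\item[(d)] If $x_k\in P_{ij}(k)$ for all $k$, then $p\la x_k\ra_k\in C_{ij}$.
\item[(e)] If $p$ preserves $\rho$ then $p\in C_{00}\cap C_{11}$.
\item[(f)] The function $\sigma_0$ is a register.
\end{enumerate}
\end{claim}
\begin{proof}
For each $n$, the condition defining $C_{ij}$ says that a certain set belongs to the ultrafilter, so $C_{ij}$ is closed. If $x\in C_{hi}$ and $x'\in C_{ij}$, then $\sigma_j(n+m+x')=\sigma_i(n+m)=\sigma_h(n)$ for $x$-most $m$. This proves (a).

For fixed $n$ and $k$, the set of $m$ with $(n+m)\bmod2^k=n\bmod2^k$ belongs to every element of $\mathbb H$. Together with (\ref{read}), this gives (b). It also gives (c), since for $p$-most $m$ we have
$$\sigma_j(n+m+x_{v(m)})=\sigma_i((n+m)\bmod2^k)=\sigma_i(n\bmod2^k).$$
For (d), note that $p$-most $m$ satisfy $2^{v(m)}>n$, and for these $m$ we have
$$\sigma_j(n+m+x_{v(m)})=\sigma_i((n+m)\bmod2^{v(m)})=\sigma_i(n).$$

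For (e), fix $n$ and $j$, and let $\rho(n)=(I_0,I_1)$. For $p$-most $m$ we have $\rho(n+m)=(I_0,I_1)$ as well. If $I_j=\go(k,i)$ then we also have $(n+m)\bmod2^k=n\bmod2^k$ for $p$-most $m$. So in both cases of (\ref{read}) we get $\sigma_j(n+p)=\sigma_j(n)$. Finally, $c(\halt(t),\halt(t))$ sets $\sigma_0$ to $t$, which proves (f).
\end{proof}

We single out the elements
$$c_k=c(\go(k,0),\go(k,0)),\qquad a=e\la c_k\ra_k,\qquad b=e\la c(\go(k,1),\go(k,1))\ra_k.$$
By parts (b) and (d) of Claim \ref{pointers},
$$a\in D\cap C_{00}\cap C_{01}\qquad\text{and}\qquad b\in C_{10}\cap C_{11}.$$
In particular $C_{00}$ and $C_{11}$ are non-empty, so they are closed subsemigroups.

\medskip
\textit{Stage 3.} Call an idempotent \textit{good} if it belongs to $D$ and preserves some register. In the next claim we also allow $q=0$, meaning that $q$ is to be omitted from every sum. This case will provide our first good idempotent.

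\begin{claim}\label{pair}
Let $q$ be a good idempotent, or let $q=0$. Then there exist a good idempotent $q'$ with $q+q'=q'+q=q'$, and an element $\xi\in q+C+q'$, such that for all $y_0,y_1\in D+q'$ there is $\alpha\in C$ with
$$\alpha+\xi=y_0\qquad\text{and}\qquad\alpha+q'=y_1.$$
\end{claim}
\begin{proof}
Let $\rho$ be a register preserved by $q$ or, if $q=0$, the register given by Claim \ref{first}. We use the notation of Stage 2 for this $\rho$. If $q\neq0$ then $q\in C_{00}\cap C_{11}$, by Claim \ref{pointers}(e).

We start by choosing $q'$. In the semigroup $C_{00}$, take a minimal right ideal $R_0\subseteq q+a+C_{00}$ and a minimal left ideal $L_0\subseteq C_{00}+q$, and let $q'$ be an idempotent in $R_0\cap L_0$. Then $q+q'=q'+q=q'$. Since $q+a\in D$ and $D$ is a right ideal of $C$, we have $q'\in D$. Also $q'$ preserves the register $\sigma_0$, by the definition of $C_{00}$. So $q'$ is good.

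Next we find pointers for mode 1 that are erased by $q'$. Fix $l\in\N_0$. By parts (b), (c) and (d) of Claim \ref{pointers},
$$e\la c(\go(k,0),\go(l,1))\ra_k\in C_{00}\cap P_{11}(l).$$
Hence, by part (c) again, $C_{00}\cap P_{11}(l)$ is a left ideal of $C_{00}$, and so it contains an idempotent $d_l$ of $R_0$. Thus
$$d_l\in P_{11}(l)\qquad\text{and}\qquad d_l+q'=q'.$$

We use these to choose $\xi$. For $k\in\N_0$, let
$$T_k=\{p\in C_{11}:p+q'=c_k+q'\}.$$
The element $c_k\la d_l\ra_l$ lies in $C_{11}$, by Claim \ref{pointers}(d), and $c_k\la d_l\ra_l+q'=c_k\la q'\ra_l=c_k+q'$. So $T_k$ is non-empty. As $p'+c_k=c_k$ for every $p'\in C$, it is a left ideal of $C_{11}$. Take a minimal right ideal $R_1\subseteq q+C_{11}$ of $C_{11}$, and for each $k$ take an idempotent $\mu_k\in R_1\cap T_k$. Now put
$$\xi=\mu_0+b+q',$$
so that $\xi\in q+C+q'$. Since $\mu_k+\mu_0=\mu_0$ and $\mu_k\in T_k$, we have
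$$\mu_k+\xi=\xi\qquad\text{and}\qquad\mu_k+q'=c_k+q'\qquad\text{for all }k.$$
By Claim \ref{rules}, it follows that for every $x\in C$ we have
\begin{equation}\label{switch}
x\la\mu_k\ra_k+\xi=x+\xi\qquad\text{and}\qquad x\la\mu_k\ra_k+q'=x\la c_k\ra_k+q'=a+q'.
\end{equation}
So $x$ is retained when we add $\xi$, and is forgotten when we add $q'$.

We also need to be able to return to $q'$ from both $\xi$ and $a+q'$. By Claim \ref{pointers}(a),
$$a+\mu_0+b\in C_{01}+C_{11}+C_{10}\subseteq C_{00}.$$
Hence $a+\xi\in C_{00}+q'=L_0$, and of course $a+q'\in L_0$ too. Since $L_0$ is a minimal left ideal, $C_{00}+z=L_0$ for every $z\in L_0$. So there exist $u_0,u_1\in C$ with
\begin{equation}\label{return}
u_0+\xi=q'\qquad\text{and}\qquad u_1+a+q'=q'.
\end{equation}

Now let $y_0,y_1\in D+q'$, and note that $y_0+q'=y_0$ and $y_1+q'=y_1$. As $D$ is a right ideal of $C$, we can write $y_0+u_0=e\la x_l\ra_l$, where $x_l\in e+C$ for all $l$. Define
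$$\nu_l=x_l\la\mu_k\ra_k\qquad\text{and}\qquad\alpha=(y_1+u_1)\la\nu_l\ra_l.$$
These belong to $C$, by Claim \ref{rules}(b). By (\ref{switch}), $\nu_l+\xi=x_l+\xi$ and $\nu_l+q'=a+q'$ for all $l$. Using parts (a) and (c) of Claim \ref{rules}, and then (\ref{return}), we obtain
\begin{align*}
\alpha+\xi&=(y_1+u_1)\la x_l\ra_l+\xi=e\la x_l\ra_l+\xi=y_0+u_0+\xi=y_0,\\
\alpha+q'&=(y_1+u_1)\la a+q'\ra_l=y_1+u_1+a+q'=y_1.
\end{align*}
This proves the claim.
\end{proof}

\textit{Stage 4.} Applying Claim \ref{pair} with $q=0$ gives a good idempotent $q_1$. Given $q_j$, we apply Claim \ref{pair} with $q=q_j$, and we call the resulting elements $q_{j+1}$ and $\zeta_j$ in place of $q'$ and $\xi$. Let
$$Q=q_1+C+q_1.$$
This is a semigroup contained in $D$. As $q_j+q_{j+1}=q_{j+1}+q_j=q_{j+1}$, all of the $q_j$ belong to $Q$, we have $Q_j=q_j+C+q_j$, and $Q=Q_1\supseteq Q_2\supseteq\cdots$.

To see that $Q_j$ is infinite, let $\rho$ be a register preserved by $q_j$. If $p\in C$ sets $\rho$ to $t$, then so does the element $q_j+p+q_j$ of $Q_j$. Different values of $t$ therefore give different elements of $Q_j$. This proves the first part of Theorem \ref{tool}.

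For the second part, note that $\zeta_j\in q_j+C+q_{j+1}=q_j+Q+q_{j+1}$. Moreover, for all $z_0,z_1\in Q+q_{j+1}$ there is $\alpha\in Q$ with
\begin{equation}\label{two}
\alpha+\zeta_j=z_0\qquad\text{and}\qquad\alpha+q_{j+1}=z_1.
\end{equation}
Indeed, Claim \ref{pair} gives such an $\alpha$ in $C$, and we may replace it by $q_1+\alpha+q_1$.

It is enough to treat the index sets $I=\{0,1\}^r$. We do this by induction on $r$, for all $j$ at once. If $r=0$ then $I$ has a single element $i$, and we take $j'=j$, $\xi_i=q_j$ and $\alpha=y_i$. Now suppose that $j'\geq j+1$ and $\eta_i\in q_{j+1}+Q+q_{j'}$ $(i\in\{0,1\}^r)$ have the required property at level $j+1$. For $i\in\{0,1\}^r$ put
$$\xi_{0i}=\zeta_j+\eta_i\qquad\text{and}\qquad\xi_{1i}=q_{j+1}+\eta_i.$$
These belong to $q_j+Q+q_{j'}$. Given elements $y_{si}\in Q+q_{j'}$, for $s\in\{0,1\}$ and $i\in\{0,1\}^r$, choose $\alpha_0,\alpha_1\in Q$ such that $\alpha_s+\eta_i=y_{si}$ for all $s$ and $i$. Then choose $\alpha$ as in (\ref{two}), with $z_s=\alpha_s+q_{j+1}$. We get
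$$\alpha+\xi_{si}=\alpha_s+q_{j+1}+\eta_i=\alpha_s+\eta_i=y_{si}.$$
This proves Theorem \ref{tool}, and with it Theorems \ref{main} and \ref{ramsey}.\qed

\section{The smallest ideal}
Let $K$ be the smallest two-sided ideal of $\bN$. Its closure $\overline K$ is also an ideal. An ideal is \textit{prime} if whenever it contains $p+q$ it contains $p$ or $q$, and \textit{semiprime} if this holds when $p=q$. Hindman and Strauss \cite{HSp} raised the question of whether $K$ and $\overline K$ have these properties.

For $K$, a negative answer would follow from any non-idempotent element of finite order with a multiple in $K$, so that part of the question is close to the constructions in \cite{Z3,Z4}. The point of the next result is that it deals with $\overline K$ as well.

\begin{theorem}
There exists $p\in\bN$ such that $p+p\in K$ and some member of $p$ has upper Banach density zero. In particular, neither $K$ nor $\overline K$ is semiprime.
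\end{theorem}
\begin{proof}
Let $F$ be the set of non-empty sums of distinct numbers of the form $2^{2^j}$, where $j\geq1$, and let $F_j$ consist of those sums whose largest term is $2^{2^j}$. For $m\in F_j$ put $g(m)=v(j)+1$, and let $Z=\{m+g(m):m\in F\}$. For $r\geq 1$, any $2^r$ consecutive integers include at most $2r$ elements of $F$. The set $Z$ is a union of translates of the finite sets $F_j$, and the gaps between successive translates tend to infinity. So all but finitely many intervals of length $2^r$ contain at most $2r$ elements of $Z$, and hence $Z$ has upper Banach density zero.

The elements of $\mathbb H$ that contain $F$ form a closed subsemigroup. For each $n\in\N$, those that contain $g^{-1}(n)$ form a left ideal of it. We may therefore choose idempotents $e_n$, all in one minimal right ideal of this semigroup, with $g^{-1}(n)\in e_n$. Then $e_n+e_1=e_1$ for all $n$. Take any $z\in K$, and put
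$$s=\lim_{n\to z}\,(n+e_n)\qquad\text{and}\qquad p=e_1+s.$$
We have $s+e_1=\lim_{n\to z}(n+e_1)=z+e_1$, and so $p+p=e_1+z+e_1+s\in K$.

Now fix $l\in F$ and $n\in\N$. For $e_n$-most $m$ we have $l+m\in F$ and $g(l+m)=n$, so that $l+n+m\in Z$. Thus $Z\in l+n+e_n$. Letting $n\to z$ and then $l\to e_1$ gives $Z\in p$. Finally, every member of an ultrafilter in $\overline K$ is piecewise syndetic \cite[Section 4.4]{HS}, and so has positive upper Banach density. Hence $p\notin\overline K$.
\end{proof}

\section{Open Problems}
Theorem \ref{main} describes the finite subsemigroups of $\bN$ up to homomorphic images. What happens up to isomorphism?

Here there is a further restriction. Write $x\leq y$ if $x\in\beta\mathbb Z+y$. It is known that any two elements lying above a common element are comparable (see \cite[Chapter 6]{HS}). It follows that the sum of two commuting idempotents is one of the two, so that the semigroup of non-empty subsets of $\{1,2\}$ under union does not embed in $\bN$. It is natural to ask whether this restriction and Zelenyuk's theorem account for everything.

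\begin{question}
Let $S$ be a finite aperiodic monoid with a preorder $\leq$ in which any two elements above a common element are comparable. Suppose that, for all $s,t,x,y\in S$, we have $sx\leq x$, and that if $x\leq y$ then $xs\leq ys$ and also $ys=yt$ implies $xs=xt$. Must $S$ embed in $\bN$?
\end{question}

We also do not know whether the combinatorial conclusion of Theorem \ref{ramsey} by itself forces $L$ to be star-free. The sequences there are allowed to depend on the colouring, so it is not clear that they give rise to a finite semigroup of ultrafilters. The basic case concerns the words of odd length.

\begin{question}
Does there exist a set $E\subseteq\N$ such that, for every finite colouring of $\N$, there is a sequence $x_1<x_2<\cdots$ whose sums of an odd number of distinct terms form a monochromatic subset of $E$, and whose non-empty sums of an even number of distinct terms form a monochromatic subset of $\N\setminus E$?
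\end{question}

A negative answer would strengthen the fact that $\bN$ has no subgroup of order 2. However, Corollary \ref{action} shows that parity can be tracked exactly once the last summand is taken from a separate ultrafilter.

\end{document}
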